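# Halving the exponent for weak ε-nets

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *weak ε-net* for a finite set $P\subset\mathbb R^d$ is a set of points meeting every convex set that contains at least $\varepsilon|P|$ points of $P$. Let $f_d(\varepsilon)$ be the smallest size that always suffices. Throughout, $d$ is fixed and $0<\varepsilon\le 1/2$. Alon, Kalai, Matoušek and Meshulam [2] called estimating $f_d$ "one of the truly important open problems in combinatorial geometry".

**Previous results.** Alon, Bárány, Füredi and Kleitman [1] proved that $f_d(\varepsilon)$ is finite. Chazelle et al. [7] proved $f_d(\varepsilon)\le\varepsilon^{-d-o(1)}$; see also [15]. The best exponents known are due to Rubin [18, 19]. They are $3/2$, $2.558$ and $3.48$ for $d=2,3,4$, and
$$\big(d+\sqrt{d^2-2d}\big)/2=d-\tfrac12-o(1)\qquad\text{for } d\ge5.$$
No exponent of the form $cd$ with $c<1$ was known. The lower bound $\Omega(\varepsilon^{-1}\log^{d-1}(1/\varepsilon))$ of Bukh, Matoušek and Nivasch [5] was recently improved for $d\ge 3$ by Bhore, Browne and Zheng [4]. Their exponent is $3/2$ for $3\le d\le6$ and $\sqrt{d/2}+O(1)$ in general.

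**New results.** The main theorem asymptotically halves the exponent in the upper bound.

**Theorem 1.** *For $d\ge4$,*
$$f_d(\varepsilon)=O_d\big(\varepsilon^{-\alpha}\log^5(1/\varepsilon)\big),\qquad \alpha=\tfrac d2+\tfrac32\sqrt d+1 .$$
*More generally, let $J$ be an integer with $(d+2)/2\le J\le d$, and put $m=\lceil d/2\rceil+1$ and $b=\lfloor J/(2J-d)\rfloor$. If $s\ge1$ satisfies*
$$m+1+b+\frac{J-b}{s}\le J+s, \tag{1}$$
*then the bound holds with $\alpha=J+s-1$.*

This improves on [19] for every $d\ge10$. For $d\ge15$, use the closed formula. For $d=10,\dots,14$, take $(J,s)=(7,3),(8,3.2),(9,3),(9,3.4),(10,3)$, which give $\alpha=9,\,10.2,\,11,\,11.4,\,12$.

A multiset $N$ is a *one-sided ε-approximant* for $P$ if $|C\cap N|/|N|\ge|C\cap P|/|P|-\varepsilon$ for every convex $C$. Bukh and Nivasch [6] proved that these exist with size bounded by a tower of height $d$ in $\varepsilon^{-O_d(1)}$. They posed finding a reasonable bound as their main problem. We settle it with a polynomial bound.

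**Theorem 2.** *Every finite $P\subset\mathbb R^d$ has a one-sided ε-approximant of size $O_d(\varepsilon^{-d-3}\log^3(1/\varepsilon))$.*

We also asymptotically double the exponent in the lower bound of [4].

**Theorem 3.** *If $k\ge2$ and $d\ge k(k+3)/2-1$, then $f_d(\varepsilon)=\Omega_k(\varepsilon^{-k})$. In particular $f_4(\varepsilon)=\Omega(\varepsilon^{-2})$.*

The optimal exponent for weak nets thus lies between $\sqrt{2d}-O(1)$ and $d/2+O(\sqrt d)$. We do not determine it, and we do not improve the upper bound for $d\le9$.

**Method.** One step in the proof of Theorem 1 uses the tight families of Rubin's point-selection theorem [20]. He works top-down, passing to denser sub-instances until homogeneity produces a *tight family*: groups of points all of whose rainbow simplices share a point. The pigeonhole principle then yields a point in many simplices.

We find tight families inside arrays of points sampled from $J$-wise intersections of heavy sets, where $J\approx d/2$. The new feature is that the common point is determined by about $d/2$ points of the set to be pierced, together with data independent of that set. Each of these $d/2$ points costs one factor of $\varepsilon$.

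## 2. Tools

A *subgrid* of $[N]^J$ of side $n$ is a product $G=G_1\times\dots\times G_J$ with all $|G_k|=n$. We identify it with $[n]^J$ in the order-preserving way. A *chain* is a sequence of grid points that strictly increases in every coordinate. In (T1) and (T2), $N$ is sufficiently large in terms of the other parameters.

**(T1) Product Ramsey theorem** [9]. If the chains of a given length in $[N]^J$ are coloured with a bounded number of colours, then some subgrid of side $n$ is monochromatic.

**(T2) Fishburn–Graham** [8]. For every $\varphi:[N]^J\to\mathbb R$ there are a subgrid of side $n$, a coordinate $k$ and a sign such that, on the subgrid, $\pm\varphi(u)\le\pm\varphi(u')$ whenever $u_k<u'_k$. (Break ties arbitrarily and take a lexicographically monotone subarray.)

**(T3) VC theory** [10, 21]; see [16]. Consider a class of VC-dimension $v$.
- It has $O_v(N^v)$ traces on $N$ points.
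- Every probability measure has a δ-net of size $O(v\delta^{-1}\log(2/\delta))$ and a δ-approximation of size $O(v\delta^{-2}\log(2/\delta))$. Both are obtained by random sampling.
- As $N\to\infty$, a sample of size $N$ is an $N^{-1/3}$-approximation with probability $1-o(1)$, uniformly over the measure.

Halfspaces have VC-dimension $d+1$. Polytopes with at most $v$ vertices have VC-dimension $O_d(v\log v)$, by Kupavskii [13].

**(T4) Kalai's fractional Helly theorem** [11]. Suppose that $d+1$ independent random members of a finite weighted family of convex sets in $\mathbb R^d$ have a common point with probability at least $1-\gamma$. Then some point lies in a random member with probability at least $1-\gamma^{1/(d+1)}$. (The weighted form follows by repeating sets and taking a limit.)

We also use Helly's theorem and the centerpoint theorem [14], and the minimax theorem.

For a probability measure $\mu$ on $P$ and a set $X\subseteq P$, define
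$$\operatorname{dep}_X(q)=\min\{\mu(X\cap H): H\ni q\text{ a closed halfspace}\}.$$
For $\delta>0$, the region $\{\operatorname{dep}_X\ge\delta\}$ is the intersection of the hulls $\operatorname{conv}S$ over all $S\subseteq X$ with $\mu(X\setminus S)<\delta$. It is therefore compact and convex.

## 3. Tight families in arrays

Fix $J,m,b$ as in Theorem 1, so that $1\le b\le J/2$. Put
$$K=2\log(4d+4)+5,\qquad M=3d+4,\qquad L=M+7,$$
where logarithms are natural.

### 3.1 A normal form

The first lemma extends Pór's normal form for vector sequences [17] to arrays.

**Lemma 4.** *Given $n$, let $N$ be sufficiently large. For every $z:[N]^J\to\mathbb R^{d+1}\setminus\{0\}$ there are a subgrid $G$ of side $n$, a subspace $E\supseteq z(G)$ of dimension $e+1$, and a basis $\ell_0,\dots,\ell_e$ of $E^*$ with the following properties on $G$.*

*(a) All $\ell_i(z(u))$ are positive.*

*(b) For $i<j$, the function $\varphi_{ij}(u)=\log\big(\ell_j(z(u))/\ell_i(z(u))\big)$ has an* owner *$k\in[J]$. This means that $\varphi_{ij}(u')-\varphi_{ij}(u)\ge K$ whenever $u_k<u'_k$.*

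*(c) If two of these functions have different owners, then for one of them all the differences in (b) exceed the oscillation (maximum minus minimum) of the other by at least $K$.*

*(d) The space $E$ and each $\ker\ell_i$ are spanned by entries $z(v)$ with $v_k\notin G_k$ for all $k$.*

*The lemma holds for any number $J\ge1$ of coordinates.*

**Proof.** We pass to subgrids a bounded number of times, always keeping the side large.

By (T1), assume that for each length up to $d+2$, the chains of that length are either all linearly independent or all dependent. Let $e+1$ be the largest length of an independent chain. Let $E$ be spanned by the first $e+1$ diagonal entries, and delete the first $e+1$ values of every coordinate. Each remaining grid point extends this diagonal chain, so its entry lies in $E$. Fix a determinant on $E$. By (T1), we may assume that it is positive on all chains of length $e+1$.

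For $1\le h\le e$, consider a chain with entries
$$v_1,\dots,v_{h-1},\ p_1,p_2,p_3,p_4,\ w_{e-h},\dots,w_1.$$
Write $[p,p']=\det(v_1,\dots,v_{h-1},p,p',w_{e-h},\dots,w_1)$ and
$$\chi(p_1,p_2,p_3,p_4)=\frac{[p_1,p_3][p_2,p_4]}{[p_1,p_2][p_3,p_4]}.$$
By (T1), we may assume that $\chi\ge2$ holds for all such chains or for none.

To exclude the second case, take a chain with five middle entries $p_1,\dots,p_5$. The bracket is a determinant on a two-dimensional quotient, and $\chi$ is unchanged by positive rescaling of its arguments. So we may take $p_5=(0,1)$ and $p_j=(1,\xi_j)$ with $\xi_1<\dots<\xi_4$. Then
$$\chi(p_2,p_3,p_4,p_5)=\frac{\xi_4-\xi_2}{\xi_3-\xi_2},\qquad \chi(p_1,p_2,p_3,p_4)\ge\frac{\xi_4-\xi_2}{\xi_4-\xi_3},$$
and one of these is at least 2.

Now let $v_1,\dots,v_e$ be the first $e$ diagonal entries and $w_e,\dots,w_1$ the last $e$. Delete their coordinate values and define
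$$\ell_h(x)=\det(v_1,\dots,v_h,x,w_{e-h},\dots,w_1),\qquad 0\le h\le e.$$
These functionals satisfy (a) and (d). They form a basis, because $\ell_h$ vanishes at $v_1,\dots,v_h$, does not vanish at $v_{h+1}$ when $h<e$, and $\ell_e\ne0$. If $(u,u')$ is a chain, then
$$\varphi_{h-1,h}(u')-\varphi_{h-1,h}(u)=\log\chi\big(v_h,z(u),z(u'),w_{e-h+1}\big)\ge\log2.$$
So every $\varphi_{ij}$ increases by at least $\log 2$ at each step of a chain.

Apply (T2) to every $\varphi_{ij}$. The sign must be $+$. Thin out all coordinates so that, between any two retained values, the old grid has a diagonal chain with at least $K/\log2$ steps. Comparing $u$ and $u'$ with the ends of that chain gives (b).

For (c), take $\varphi,\varphi'$ with owners $k\ne k'$, and a target side $n'$. A *slab* of either function consists of the grid points whose owner coordinate lies in a given run of $n'$ consecutive values. Let $\omega$ be the least oscillation of either function on one of its own slabs, and say that $\varphi'$ attains it. Restrict coordinate $k'$ to that slab, and keep every $(n'+1)$-st value of coordinate $k$. Between two retained values of coordinate $k$ lies an old slab on which $\varphi$ oscillates by at least $\omega$. By (b), the corresponding differences of $\varphi$ are at least $\omega+2K$. Repeat this for all pairs. All four properties persist in subgrids. ∎

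### 3.2 A tightness criterion

The next lemma is in the spirit of the stretched-grid computations of [5]. Each vector in the combination $q$ accounts for *two* coordinates, which is why $d/2$ points will suffice.

**Lemma 5.** *Let $z_0,\dots,z_{(f+1)L}$ be vectors in a space with coordinates $x_0,\dots,x_f$. Suppose that all $x_i(z_t)$ are positive, and that each function $r_i(t)=\log\big(x_i(z_t)/x_{i-1}(z_t)\big)$ increases by at least $K$ at each step.*

*Let $I$ be either the even or the odd numbers in $\{0,\dots,f+1\}$, and call the numbers in $\{1,\dots,f\}\setminus I$* junctions. *Let $\lambda_i>0$, for $i\in I$, satisfy*
$$r_i(iL-3)\le\log\frac{\lambda_{i+1}\,x_i(z_{(i+1)L})}{\lambda_{i-1}\,x_{i-1}(z_{(i-1)L})}\le r_i(iL+3) \tag{2}$$
*at every junction $i$. Then $q=\sum_{i\in I}\lambda_iz_{iL}$ is a positive combination of every transversal of the groups*
$$S_j=\{z_t: jL+4\le t\le (j+1)L-4\},\qquad 0\le j\le f.$$

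**Proof.** For each $j\in\{0,\dots,f\}$, exactly one $i\in\{j,j+1\}$ lies in $I$. Put $Q_j=\lambda_ix_j(z_{iL})$ for this $i$. Then
$$\log(Q_j/Q_{j-1})\in[r_j(jL-3),\,r_j(jL+3)]\qquad(1\le j\le f).$$
Indeed, for $j\in I$ this logarithm equals $r_j(jL)$, and for a junction the claim is (2).

Use the coordinates $\xi_j=x_j/Q_j$. At $z_t$, the ratio $\xi_j/\xi_{j-1}$ is at least $\exp(K)$ if $t\ge jL+4$, and at most $\exp(-K)$ if $t\le jL-4$.

Consequently, for $i\in I$, the coordinates $i-1$ and $i$ of $\lambda_iz_{iL}$ equal 1 (when they exist), and its other coordinates are at most $\exp(-K)$. So every coordinate of $q$ lies in $[1,5/4]$.

For a vector in $S_j$, coordinate $j$ exceeds every other coordinate by a factor of at least $\exp(K)$. After positive rescaling, a transversal therefore forms the columns of a matrix $\mathrm{Id}+W$ with operator norm $\|W\|_\infty\le1/4$. The vector $(\mathrm{Id}+W)^{-1}q$ differs from $q$ by at most $\frac13\cdot\frac54<1$ in each coordinate, so it is positive. ∎

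### 3.3 Locating the common point

Let $y:[n]^J\to\mathbb R^d$ be an array, and write $\hat y=(1,y)$. A set $B\subset[J]$ and values $a\in[n]^B$ define the *slice* $\{u:u_k=a_k\text{ for all }k\in B\}$. A grid point $u$ is *outer* if $u_k\ne a_k$ for all $k\in B$. A subset of the slice is *scattered* if any two of its members differ in every coordinate outside $B$.

Let $T=(u^1,\dots,u^l)$, with $l\le m$, be distinct points of the slice. A *candidate flat* is a set of the form
$$\Big\{\sum_j\lambda_j\,y(u^j):\ \sum_j\lambda_j=1,\ \lambda\text{ satisfies the imposed equations}\Big\}.$$
For each $j<l$ we may impose one equation
$$\lambda_{j+1}\,\ell'(\hat y(u^{j+1}))\,\ell(\hat y(v))=\lambda_j\,\ell(\hat y(u^j))\,\ell'(\hat y(v)). \tag{3}$$
Here $v$ is outer. The nonzero functionals $\ell,\ell'$ are defined on a subspace containing $\hat y(T)$ and $\hat y(v)$. That subspace and both kernels must be spanned by outer entries of $\hat y$.

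Equation (3) does not depend on the scaling of $\ell$ and $\ell'$. Hence a candidate flat is specified by one of $O_{d,n}(1)$ lists of grid indices, which we call *descriptions*. Given its description, the flat depends only on $y(T)$ and the outer entries.

**Proposition 6.** *There is $n=n(d,J)$ such that every array $y:[n]^J\to\mathbb R^d$ has a slice with $1\le|B|\le b$, a candidate flat $F$ with $\dim F\le|B|-1$, and a point $q\in F$ with the following property. Every closed halfspace containing $q$ contains the entries of a scattered $M$-element subset of the slice.*

**Proof.** Apply Lemma 4 to $\hat y$, and write $\varphi_h=\varphi_{h-1,h}$ for $1\le h\le e$. Say that $k$ *owns* $h$ if it owns $\varphi_h$. Let $n_k$ be the number of indices owned by $k$, so that $\sum_k n_k=e\le d$.

**Step 1: choosing $B$.** Build a multigraph on $[J]$ as follows. Whenever $h<h'$ are consecutive among the indices owned by $k$, and $h<h'-1$, join $k$ to the owner of $\varphi_{h,h'-1}$. We claim that some connected component $B$ satisfies
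$$|B|\le b,\qquad \sum_{k\in B}n_k\le2|B|-1. \tag{4}$$

Suppose first that some $n_k=0$. Increasing all other coordinates while decreasing coordinate $k$ increases every $\varphi_h$, and hence every $\varphi_{ij}$. So $k$ owns no $\varphi_{ij}$. It is an isolated vertex, and $B=\{k\}$ works.

Otherwise, each component $B$ has at most $\sum_{k\in B}(n_k-1)$ edges. Since it is connected, $\sum_{k\in B}n_k\ge2|B|-1$. If equality holds for $g$ components, then $d\ge2J-g$. Thus $g\ge2J-d$, and one of these components has at most $b$ vertices. This proves the claim.

**Step 2: a diagonal of the slice.** In the subgrid, choose values $a,a'$ for the coordinates in $B$ with $a_k\neq a'_k$ for every $k\in B$. Let $z_t$ be the entry of $\hat y$ whose $B$-coordinates are $a$ and whose other coordinates all equal $t$. Define $z'_t$ in the same way using $a'$. The $z_t$ form a scattered subset of the slice, and the $z'_t$ are outer. We pass to subsequences of the index $t$ several times, each time relabelling it $0,1,2,\dots$

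Lemma 4 with one coordinate gives a subsequence of $(z_t)$ and coordinates $x_0,\dots,x_f$ as in Lemma 5. These are defined on a subspace of $E$, so $f\le e$.

Expand each $\ell_h$ in these coordinates. Two nonzero terms of such an expansion have absolute values within a factor less than $\exp(K/2)$ for at most one $t$. Delete these values of $t$. Then pass to a subsequence on which the largest term of each $\ell_h$ has a fixed index $\iota(h)$. That term is positive, and there are constants $c_h$ with
$$\big|\log\ell_h(z_t)-\log x_{\iota(h)}(z_t)-c_h\big|\le\tfrac12. \tag{5}$$
If the owner of $\varphi_{ij}$ is outside $B$, then $\varphi_{ij}$ increases by at least $K>2$ at each step of $t$. By (5), this forces
$$\iota(i)<\iota(j). \tag{6}$$

Call $h$ *visible* if its owner is outside $B$. For visible $h$, put
$$I_h=\{\iota(h-1)+1,\dots,\iota(h)\},\qquad R_h=\sum_{i\in I_h}r_i.$$
The interval $I_h$ is nonempty by (6). Writing $\varphi_h(z_t)$ for the value at the corresponding grid point, (5) gives
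$$|\varphi_h(z_t)-R_h(t)-(c_h-c_{h-1})|\le1. \tag{7}$$

Take $t<c<t'$. Switch the summands of $R_h$ from time $t'$ to time $t$ one at a time, starting with the smallest index. The sum decreases from $R_h(t')$ to $R_h(t)$, so some $i\in I_h$ satisfies
$$R^-(t)+r_i(t)+R^+(t')\ \le\ R_h(c)\ \le\ R^-(t)+r_i(t')+R^+(t'). \tag{8}$$
Here $R^-$ and $R^+$ are the sums of the $r_j$, $j\in I_h$, over $j<i$ and over $j>i$ respectively. By Ramsey's theorem, we may assume that a single index $i=i(h)$ works for all $t<c<t'$.

**Step 3: the map $h\mapsto i(h)$ is injective.** Let $h<h'$ be consecutive among the indices owned by some $k\notin B$. Either $h=h'-1$, or the owner of $\varphi_{h,h'-1}$ lies in the component of $k$ and is therefore outside $B$. In both cases $\iota(h)\le\iota(h'-1)$, using (6) in the second. So the intervals $I_h$ belonging to one owner are pairwise disjoint.

For different owners, apply the upper bound in (8) at $(t,c,t')=(0,2,3)$ and the lower bound at $(0,1,3)$. This gives
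$$R_h(2)-R_h(1)\le r_{i(h)}(3)-r_{i(h)}(0)\le R_h(3)-R_h(0).$$
If $i(h)=i(h')$, then $R_h(2)-R_h(1)\le R_{h'}(3)-R_{h'}(0)$, and the same holds with $h$ and $h'$ exchanged. By (7) and $K>4$, this contradicts Lemma 4(c).

By (4), at most $f-(e-2|B|+1)\le2|B|-1$ indices in $\{1,\dots,f\}$ are not of the form $i(h)$. We can therefore choose the parity in Lemma 5 so that at most $|B|-1$ junctions are not of this form. Call these junctions *free*.

**Step 4: the weights.** Let $T$ consist of the grid points of the vectors $z_{iL}$, $i\in I$. There are at most $\lceil(f+2)/2\rceil\le m$ of them. At a junction $i=i(h)$, put $t=(i-1)L$, $c=iL$ and $t'=(i+1)L$, and impose
$$\frac{\lambda_{i+1}\,\ell_h(z_{t'})}{\lambda_{i-1}\,\ell_{h-1}(z_t)}=\frac{\ell_h(z'_c)}{\ell_{h-1}(z'_c)}. \tag{9}$$
By Lemma 4(d), this equation has the form (3). The resulting candidate flat $F$ has dimension at most the number of free junctions, so $\dim F\le|B|-1$.

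We check that (9) implies (2). Since $h$ is visible,
$$\varphi_h(z_{c-1})\le\varphi_h(z'_c)\le\varphi_h(z_{c+1}).$$
Combining this with (5), (7) and (9), the quantity
$$\Gamma=\log\frac{\lambda_{i+1}\,x_{\iota(h)}(z_{t'})}{\lambda_{i-1}\,x_{\iota(h-1)}(z_t)}$$
lies in $[R_h(c-1)-2,\ R_h(c+1)+2]\subseteq[R_h(c-2),\ R_h(c+2)]$. The logarithm in (2) equals $\Gamma-R^-(t)-R^+(t')$. By (8) and monotonicity,
$$R_h(c+2)\le R^-(t)+r_i(c+3)+R^+(c+3)\le R^-(t)+r_i(c+3)+R^+(t'),$$
$$R_h(c-2)\ge R^-(c-3)+r_i(c-3)+R^+(t')\ge R^-(t)+r_i(c-3)+R^+(t').$$
So (2) holds.

At each free junction, choose any ratio satisfying (2). Normalize so that $\sum\lambda_i=1$. This gives a point $q\in F$. All the vectors $z_t$ have first coordinate 1, so by Lemma 5 the point $q$ lies in the convex hull of every transversal of $S_0,\dots,S_f$. A closed halfspace containing $q$ must therefore contain an entire group, since otherwise some transversal would lie in its complement. Each group is indexed by a scattered set of size $M$. ∎

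## 4. A selection theorem for depth

Fix $s$ satisfying (1), and put $A=J+s$. In this section, constants depend only on $d$, $J$ and $s$.

**Theorem 7.** *Let $\mu$ be a probability measure on a finite set $P\subset\mathbb R^d$. Let $\nu$ be a probability distribution on subsets of $P$ with $\mathbb E_{X\sim\nu}\,\mu(X)\ge\varepsilon$. Then some $q\in\mathbb R^d$ satisfies $\mathbb E_{X\sim\nu}\operatorname{dep}_X(q)=\Omega(\varepsilon^A)$.*

**Proof.**

**Step 1: passing to a densest sub-instance.** For sub-measures $\mu'\le\mu$ and $\nu'\le\nu$, let $\rho(\mu',\nu')$ be the probability that $p\in X$ when $p$ and $X$ are drawn independently from their normalizations. Maximize
$$\|\mu'\|\,\|\nu'\|\,\rho(\mu',\nu')^A,$$
where $\|\cdot\|$ is total mass and the value is 0 if either mass is 0. The maximum exists by compactness and is at least $\varepsilon^A$.

Expected depth in the original instance is at least $\|\mu'\|\|\nu'\|$ times expected depth in the normalized sub-instance. So we may replace $(\mu,\nu)$ by the normalized maximizer and discard points of mass zero. Let $\rho$ be its density. It suffices to find a point of expected depth $\Omega(\rho^A)$, and all sub-measures now satisfy
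$$\|\mu'\|\,\|\nu'\|\,\rho(\mu',\nu')^A\le\rho^A. \tag{10}$$

Let $\deg p=\nu\{X:p\in X\}$. Reducing the mass of $p$ by a small amount $t$ in (10) gives $(1-t)^{1-A}(\rho-t\deg p)^A\le\rho^A$. Differentiating at $t=0$ yields
$$\deg p\ge(1-1/A)\rho\ge\rho/2.$$
Let $\nu_p$ be $\nu$ conditioned on $p\in X$, and put $\kappa(p,y)=\nu_p\{X:y\in X\}/\rho$. For $t>0$ we have
$$\mu\{p:\deg p\ge t\rho\}\le t^{-A},\qquad \mu\{y:\kappa(p,y)\ge t\}\le2\rho^{-1}t^{-A}. \tag{11}$$
Both follow from (10) by restricting $\mu$ to the displayed set. For the second, also restrict $\nu$ to the sets containing $p$.

**Step 2: one sample.** Draw $p\sim\mu$. Draw $U=(X_1,\dots,X_J)$ independently from $\nu_p$. Then draw $y$ from $\mu$ conditioned on $\bigcap_kX_k$, which contains $p$. Write
$$w(U)=\mu\Big(\bigcap_kX_k\Big),\qquad w_k(U)=\mu\Big(\bigcap_{j\ne k}X_j\Big).$$
For a constant $\Lambda\ge1$, call the outcome *regular* if

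- (R1) $w(U)\ge\rho^J/\Lambda$;
- (R2) $w(U)\ge\rho\,w_k(U)/\Lambda$ for every $k$;
- (R3) $\kappa(p,y)\le\kappa_0:=(\Lambda^2/\rho)^{1/s}$.

We claim that the outcome is irregular with probability $O(1/\Lambda)$. The law of $U$ has density at most $(2/\rho)^Jw(U)$ with respect to $\nu^J$. So (R1) fails with probability at most $2^J/\Lambda$. For each $k$, (R2) fails with probability at most
$$(2/\rho)^J\,\frac\rho\Lambda\,\mathbb E_{\nu^J}\,w_k=(2/\rho)^J\,\frac\rho\Lambda\,\mathbb E_\mu(\deg p)^{J-1}=O(1/\Lambda),$$
by (11) and $A>J$. Finally, given $p$, the probability that (R1) holds and (R3) fails is at most
$$\Lambda\rho^{-J}\sum_{y:\,\kappa(p,y)>\kappa_0}\mu(y)\big(\rho\,\kappa(p,y)\big)^J=O(\Lambda\rho^{-1}\kappa_0^{-s})=O(1/\Lambda),$$
again by (11).

Now fix $p$ and the sets $X_k$ for $k\in B$, where $|B|\le b$. Let $\theta$ be the conditional law of $y$, with irregular outcomes replaced by a dummy symbol that lies in no halfspace. On $\mathbb R^d$, the measure $\theta$ is supported in $\bigcap_{k\in B}X_k$. By (R1), (R3) and $s\ge1$,
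$$\theta(y)\le\Lambda\rho^{-J}(\kappa_0\rho)^{J-|B|}\mu(y)\le\Delta\,\mu(y),\qquad \Delta=O_\Lambda\big(\rho^{-b-(J-b)/s}\big). \tag{12}$$

We need one more fact: *for every $\gamma>0$ there is $\eta>0$, independent of $\theta$, such that $M$ independent samples from $\theta$ lie in a common closed halfspace of $\theta$-measure at most $\eta$ with probability at most $\gamma$.*

To see this, take $N$ samples and put $\eta=N^{-1/3}$. By (T3), with probability $1-o(1)$ each such halfspace contains at most $2\eta N$ of the samples, and there are $O(N^{d+1})$ traces. So $M$ randomly chosen samples lie in one of these traces with probability $o(1)+O(N^{d+1-M/3})=o(1)$.

**Step 3: an array of samples.** Let $n$ be as in Proposition 6. Draw $p\sim\mu$, and draw sets $X_{k,t}$, for $k\in[J]$ and $t\in[n]$, independently from $\nu_p$. For $u\in[n]^J$, put $U(u)=(X_{1,u_1},\dots,X_{J,u_J})$. Independently for each $u$, draw $y(u)$ from $\mu$ conditioned on $\bigcap_kX_{k,u_k}$.

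Each triple $(p,U(u),y(u))$ is distributed as in Step 2. Choose $\Lambda$ so that all $n^J$ triples are regular with probability at least $3/4$.

Given $p$ and the sets $X_{k,a_k}$, $k\in B$, of a slice, the outcomes on a scattered subset are independent. There are boundedly many slices and scattered $M$-sets. So there is a constant $\eta>0$ such that, with probability at least $1/2$, both of the following hold:

- all triples are regular;
- in every slice with $|B|\le b$, every closed halfspace containing the entries of a scattered $M$-set has $\theta$-measure greater than $\eta$.

Put $\delta=\eta/\Delta$ and $D(X)=\{\operatorname{dep}_X\ge\delta\}$. On the above event, Proposition 6 and (12) give a slice and a candidate flat $F$ with
$$\dim F\le|B|-1,\qquad F\cap\bigcap_{k\in B}D(X_{k,a_k})\ne\emptyset.$$
Let $q^*$ be the lexicographically least point of this intersection.

As in the standard proof of the fractional Helly theorem [12, 14], some $k\in B$ can be omitted without changing $q^*$. Indeed, the $|B|$ sets $F\cap D(X_{k,a_k})$ and the convex set $\{x\in F:x<_{\rm lex}q^*\}$ have no common point. By Helly's theorem in $F$, some $|B|$ of these sets already have no common point. The last set must be among them, since all the others contain $q^*$.

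By the pigeonhole principle, we can fix the slice, $T$, the description of $F$ and the omitted index $k$ so that these choices work with probability $\Omega(1)$. Write $X=X_{k,a_k}$. Let $\mathcal D$ consist of $p$, all the sampled sets except $X_{k,a_k}$, the outer entries, and the entries on $T$. Then there is a fixed function $q^*(\mathcal D)$ such that the event
$$\mathcal E=\{q^*(\mathcal D)\in D(X),\text{ and (R2) holds for }U(u)\text{ for every }u\in T\}$$
has probability $\Omega(1)$. This event depends only on $(\mathcal D,X)$.

**Step 4: making $X$ independent.** Define a second law for $(\mathcal D,X)$ by making two changes:

- draw $X$ from $\nu$ instead of $\nu_p$;
- for $u\in T$, draw $y(u)$ from $\mu$ conditioned on $\bigcap_{j\ne k}X_{j,u_j}$.

The outer entries do not involve $X$. So under the second law, $X$ is independent of $\mathcal D$. On $\mathcal E$, the ratio of the first law to the second is at most
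$$\frac1{\deg p}\prod_{u\in T}\frac{w_k(U(u))}{w(U(u))}\le\frac2\rho\Big(\frac\Lambda\rho\Big)^m.$$
Hence $\mathcal E$ has probability $\Omega(\rho^{m+1})$ under the second law. By independence, some value $q$ of $q^*(\mathcal D)$ satisfies $\nu\{X:q\in D(X)\}=\Omega(\rho^{m+1})$. Therefore
$$\mathbb E_{X\sim\nu}\operatorname{dep}_X(q)=\Omega(\delta\rho^{m+1})=\Omega\big(\rho^{m+1+b+(J-b)/s}\big)=\Omega(\rho^A),$$
where the last step is (1). ∎

## 5. Proof of Theorem 1

If $\varepsilon|P|<1$, use $P$ itself as the net. Otherwise let $\mu$ be uniform on $P$, and consider the sets $X\subseteq P$ of size $\lceil\varepsilon|P|\rceil$. They satisfy $\varepsilon\le\mu(X)\le2\varepsilon$, and it suffices to pierce their convex hulls.

Put $g_X=\operatorname{dep}_X/\mu(X)\in[0,1]$. As $q$ varies, the vector $(g_X(q))_X$ takes finitely many values. We use duality as Alon and Kleitman do [3]. By Theorem 7 and the minimax theorem, there is a finitely supported probability measure $\pi$ on $\mathbb R^d$ such that
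$$\mathbb E_{q\sim\pi}\,g_X(q)\ge\tau:=c\,\varepsilon^{A-1}\qquad\text{for every }X,$$
where $c\in(0,1)$ is a constant.

Let $j_0=\lceil\log_2(2/\tau)\rceil$. We have
$$g_X\le\tau/2+\sum_{j=1}^{j_0}2^{1-j}\,\mathbf 1[g_X\ge2^{-j}].$$
So for every $X$ there is $j\le j_0$ with $\pi\{g_X\ge2^{-j}\}\ge2^j\tau/(4j_0)$.

Take a $2^{-j}$-net $V\subseteq X$ for halfspaces, of size $O(j2^j)$. Every point outside $\operatorname{conv}V$ lies in a closed halfspace that misses $V$. Hence
$$\{g_X\ge2^{-j}\}\subseteq\operatorname{conv}V\subseteq\operatorname{conv}X.$$

Polytopes with $O(j2^j)$ vertices have VC-dimension $O(j^22^j)$. By (T3), those of $\pi$-measure at least $2^j\tau/(4j_0)$ can all be pierced by
$$O\Big(j^22^j\cdot\frac{j_0}{2^j\tau}\cdot j_0\Big)=O(j_0^4/\tau)$$
points. The union of these piercing sets over $j\le j_0$ is a weak ε-net of size $O(\varepsilon^{1-A}\log^5(1/\varepsilon))$. This proves the general statement.

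For the closed formula, take $J=\lceil(d+\sqrt d)/2\rceil$ and $s=d/2+\frac32\sqrt d+2-J$. Then
$$s\ge\sqrt d+1,\qquad b\le\frac{\sqrt d+1}2,\qquad \frac{J-b}s\le\frac{\sqrt d}2,\qquad m+1\le\frac{d+5}2.$$
The left side of (1) is at most $d/2+\sqrt d+3$, which is at most $J+s$ for $d\ge4$. ∎

## 6. Proof of Theorem 2

We use the same passage from depth to sampling. Let $\mu$ be uniform on $P$. Put $\delta=\varepsilon^{d+1}/(d+1)$ and $D(X)=\{\operatorname{dep}_X\ge\delta\}$. We claim that for every distribution $\nu$ on subsets of $P$, some $q$ satisfies
$$\nu\{X:q\in D(X)\}\ge\mathbb E_{X\sim\nu}\,\mu(X)-\varepsilon. \tag{13}$$

Call a tuple $(X_0,\dots,X_d)$ *light* if $\mu(\bigcap_i X_i)<\varepsilon^{d+1}$. If a tuple is not light, then a centerpoint of $\bigcap_i X_i$ lies in every $D(X_i)$.

Let $\gamma_p$ be the $\nu^{d+1}$-measure of the light tuples all of whose members contain $p$. Exchanging the order of summation gives $\mathbb E_{p\sim\mu}\gamma_p\le\varepsilon^{d+1}$.

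For $p$ with $\deg p>0$, apply (T4) to the sets $D(X)$ with $X\sim\nu_p$ and $\gamma=\gamma_p/(\deg p)^{d+1}$. This gives a point $q$ with
$$\nu\{X:q\in D(X)\}\ge\deg p-\gamma_p^{1/(d+1)}.$$
The same inequality is trivial when $\deg p=0$. Averaging over $p$ and applying Jensen's inequality proves (13).

By the minimax theorem, there is a finitely supported probability measure $\pi$ with $\pi(D(X))\ge\mu(X)-\varepsilon$ for all $X\subseteq P$. As in Section 5, each nonempty $D(X)$ lies in the convex hull of $v=O(\delta^{-1}\log(1/\delta))$ points of $X$.

Let $N$ be an ε-approximation of $\pi$ for polytopes with at most $v$ vertices. By (T3), we may take $|N|=O(\varepsilon^{-d-3}\log^3(1/\varepsilon))$. For a convex set $C$, the choice $X=C\cap P$ gives
$$|C\cap N|/|N|\ge\mu(X)-2\varepsilon.$$
Replacing $\varepsilon$ by $\varepsilon/2$ completes the proof. ∎

## 7. Proof of Theorem 3

For $x\in\mathbb R^{k-1}$ and $y\in\mathbb R$, let
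$$\psi(x,y)=\big(x,\ (x_ix_j)_{i\le j},\ y,\ yx\big)\in\mathbb R^{k(k+3)/2-1}.$$
For $k=2$ this is the lift that [4] applies to lattice incidences. We apply it to thin slabs instead.

Let $\eta\in(0,1)$ be small, and let $Q=[0,1]^{k-1}\times[0,k+1]$. For $(a,c)$ uniform in $[0,1]^{k-1}\times[0,1]$, define
$$S=\{(x,y)\in Q:0\le y-a\cdot x-c\le\eta\}.$$
This slab has volume $\eta$.

A point $q\in\operatorname{conv}\psi(Q)$ can be written as $\mathbb E\,\psi(X,Y)$ for a finitely supported random pair $(X,Y)$. The point $q$ determines $\mathbb EX$, $\mathbb EY$, $\operatorname{Cov}(X,Y)$ and the covariance matrix of $X$. Let this matrix have orthonormal eigenvectors $v_i$ and eigenvalues $\sigma_i^2$. If all $\sigma_i>0$, put
$$E_q=\Big\{x:\sum_i\sigma_i^{-2}\big(v_i\cdot(x-\mathbb EX)\big)^2\le k-1\Big\}.$$
If some $\sigma_i=0$, let $E_q$ be the hyperplane $v_i\cdot(x-\mathbb EX)=0$. In either case, every representation of $q$ has $X\in E_q$ with positive probability. Also $\operatorname{vol}E_q=O_k(\prod_i\sigma_i)$.

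Suppose that $q\in\operatorname{conv}\psi(S)$, and represent $q$ by a pair supported in $S$. Then $Y-a\cdot X-c\in[0,\eta]$. Taking its mean, and its covariance with $v_i\cdot X$, gives
$$\mathbb EY-a\cdot\mathbb EX-c\in[0,\eta],\qquad \big|\operatorname{Cov}(Y,v_i\cdot X)-\sigma_i^2\,a\cdot v_i\big|\le\eta\sigma_i.$$
When all $\sigma_i>0$, this confines $a$ to a box with sides $2\eta/\sigma_i$. Given $a$, it confines $c$ to an interval of length $\eta$. Thus, for every $q$,
$$\Pr[q\in\operatorname{conv}\psi(S)]\cdot\operatorname{vol}E_q\le C_k\eta^k.$$

Let $N$ be any set of at most $n_0=1/(2C_k\eta^k)$ points. For some slab $S$, the sets $E_q$ with $q\in N\cap\operatorname{conv}\psi(S)$ have total volume at most $1/2$. Remove the corresponding cylinders $E_q\times\mathbb R$ from $S$. The remainder $Z$ has volume at least $\eta/2$, and $\operatorname{conv}\psi(Z)$ misses $N$.

Each such $Z$ is a slab with at most $n_0$ quadratic regions removed. For fixed $\eta$, these sets form a class of finite VC-dimension. By (T3), there is a finite $P_0\subset Q$, independent of $N$, such that every such $Z$ contains at least an $\eta/(4k+4)$ fraction of $P_0$.

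Take $\eta=(4k+4)\varepsilon$. Then every weak ε-net for $\psi(P_0)$ has more than $n_0=\Omega_k(\varepsilon^{-k})$ points. The construction embeds in every higher dimension. ∎
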